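\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Rg}{\mathcal{R}}
\newcommand{\negl}{O(n^{-\infty})}

\begin{document}
\title{Pitman--Yor Gaussian mixtures given the Poisson sampling time: supremum norm rates and a Bernstein--von Mises theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gaussian mixtures $f=\phi_\sigma*F$, with $F$ a Dirichlet or Pitman--Yor process, are standard priors in Bayesian density estimation. Their posteriors are known to contract at nearly optimal rates in Hellinger distance. We address two further questions for a true density on the line with finite smoothness $\beta$. Does the posterior attain the optimal rate in supremum norm, and are its credible bands for the distribution function confidence bands? James \cite{James19} studies the Pitman--Yor process by conditioning on a mixed Poisson sample size, which replaces normalization by exponential tilting. We use this device to resample the posterior on one short interval at a time, and find that a posterior draw nearly maximizes the likelihood on every such interval. It follows that, given $\sigma$, the supremum norm error is $\sigma^\beta+(n\sigma)^{-1/2}$ up to logarithmic factors, for every $\beta>0$ and every discount $0\le\alpha<1$. We then obtain a Bernstein--von Mises theorem for the distribution function, in the uniform norm. At the bandwidth $n^{-1/(2\beta+1)}$ it holds for all $\beta>0$ when $\alpha=0$, and for $2\beta(1-\alpha)>1$ when $\alpha>0$. For self-similar densities both results hold with a fixed prior on $\sigma$.
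\end{abstract}

\section{Introduction}
Let $F=\sum_kP_k\delta_{U_k}$, where $(P_k)\sim\mathrm{PD}(\alpha,\theta)$ for $0\le\alpha<1$ and $\theta>-\alpha$, and the $U_k$ are independent draws from a law $G$ on $\mathbb R$. This is the Pitman--Yor process \cite{PY97}, and $\alpha=0$ gives the Dirichlet process. With $\phi_\sigma$ the $N(0,\sigma^2)$ density, set
\[
f=\phi_\sigma*F,\qquad H(t)=\int_{-\infty}^tf(x)\,dx .
\]
The use of $f$ as a prior for the density of a sample $X=(X_1,\ldots,X_n)$ goes back to Lo \cite{Lo84}. We study the posterior $\Pi(\cdot\mid X,\sigma)$ when the sample is in fact iid from a density $f_0$ of H\"older smoothness $\beta$. Write $H_0$ for the true distribution function and $H_n$ for the empirical one.

In Hellinger distance the Dirichlet mixture attains the rate $n^{-\beta/(2\beta+1)}$ up to logarithmic factors, see \cite{GV07,KRV,STG}. Scricciolo \cite{Scr} treats Pitman--Yor mixtures in $L^p$, with nearly optimal rates for analytic densities and, when $p\le2$, for finite smoothness. In supremum norm the general testing method of Gin\'e and Nickl \cite{GN11} gives $n^{-(\beta-1/2)/(2\beta+1)}$, and \cite{HRS} explains why testing arguments fall short for this loss. Optimal supremum norm rates are known for wavelet, histogram and tree priors \cite{Cas14,Cas17,Nau}. Bernstein--von Mises theorems for $H$, or for functionals of $f$, are known for priors of similar types \cite{RR,CN,CR,Cas17}. Those proofs use independent coordinates in a basis, which a mixture does not have. For species sampling priors there are such theorems when $F$ is sampled directly \cite{Lo83,James08,FV}, and for the Euclidean parameter of some semiparametric mixtures \cite{FNV}. For $f_0$ of finite smoothness, we know of no earlier proof of the optimal supremum norm rate for the mixture $f$, or of a Bernstein--von Mises theorem for $H$.

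The purpose of this paper is to prove both. The starting point is James \cite{James19}, who, following an unpublished manuscript of Pitman, conditions $F$ on the number of individuals that a mixed Poisson process has produced by time $\lambda$. This tilts the underlying subordinator, and a randomization of $\lambda$ recovers $\mathrm{PD}(\alpha,\theta)$. The same latent variable appears in \cite{JLP}. In \cite{James19} it leads to stick-breaking formulas. Here we use the fact that, given $\lambda$, disjoint intervals interact only through the observations near them. Section~\ref{s2} deduces that a posterior draw nearly maximizes the likelihood on every interval. Section~\ref{s3} turns this into a pointwise bound on $f-f_0$ (Theorem~\ref{sup}). Section~\ref{s4} gives the limit law of $\sqrt n(H-H_n)$ (Theorem~\ref{bvm}), and treats a fixed prior on $\sigma$ (Theorem~\ref{adapt}).

\begin{rem}
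We work in one dimension and do not optimize powers of $\log n$. For $\alpha>0$ we impose a tail bound on $G$ and, in Theorem~\ref{bvm}, a lower bound on $\sigma$. We do not claim that either is necessary.
\end{rem}

\subsection{Conditions on $f_0$ and $G$}
Fix $\beta>0$ and put $r=\lceil\beta\rceil-1$. The following are assumed throughout, for some $C,\tau>0$, all $x$, and all $|y|\le1$.
\begin{itemize}
\item[(F)] $f_0=e^{-V}$, where $V$ is $r$ times differentiable, $V(x)\ge|x|^\tau/C-C$, and
\[
\max_{j\le r}|V^{(j)}(x)|\le C(1+|x|)^C,\qquad |V^{(r)}(x+y)-V^{(r)}(x)|\le C(1+|x|)^C|y|^{\beta-r}.
\]
\item[(G)] $G$ has a density $g$ with $\exp\{-C(1+|x|)^C\}\le g(x)\le Cf_0(x)^\alpha$.
\end{itemize}
Condition (F) is of the type used in \cite{KRV}. For $\alpha=0$ the upper bound in (G) only says that $g$ is bounded.

\subsection{Conventions and a change of scale}
Fix $\eta\in(0,1)$, let $n^{-1}\le\sigma\le n^{-\eta}$, and set $L=\log n$. Constants $C$ may change from line to line and depend only on $f_0,g,\alpha,\theta,\beta,\eta$. All statements are for large $n$. We write $a\lesssim a'$ when $a\le L^Ca'$. A quantity is \emph{negligible}, or $\negl$, if it is uniformly $O(n^{-j})$ for every $j$.

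Choose $A=L^C$ so that, on $\{|x|\ge A\}$, we have $f_0\le n^{-2}$, $\int f_0\le n^{-2}$ and, if $\alpha>0$, $\int g\le n^{-2}$. Let $N_X$ be the counting measure of the sample. Let $\mathcal E_n$ be the event that $\max_i|X_i|\le A$ and that, for every interval $J$,
\begin{equation}\label{counts}
|N_X(J)-\E N_X(J)|\le L\sqrt{\E N_X(J)}+L^2 .
\end{equation}
Bernstein's inequality, applied to intervals between the $j/n$ quantiles of $H_0$, shows that $\mathcal E_n$ has probability tending to one. The event does not involve $\sigma$. We fix a sample in $\mathcal E_n$.

In the lemmas and proofs, until Section~\ref{fixed}, all locations are divided by $\sigma$ and the names $X_i,F,G,f,H$ are kept. The kernel is then $\phi=\phi_1$, and $N_X$ has mean density
\[
m(x)=n\sigma f_0(\sigma x)\le Cn\sigma .
\]
By (F), and since $m\le1/n$ for $|x|\ge A/\sigma$, we have for each fixed $a$
\begin{equation}\label{slow}
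\frac{1+m(x+y)}{1+m(x)}\to1\quad\text{uniformly in }x\in\mathbb R,\ |y|\le L^a .
\end{equation}
A \emph{cell} is an interval $c=[j,j+1)$ with $j\in\mathbb Z$, and $m_c=m(j)$. Let $\Rg$ be the union of the cells that meet $[-2A/\sigma,2A/\sigma]$. A \emph{block} is a union of consecutive cells of $\Rg$. On $\Rg$ the density of $G$ is at least $\exp(-L^C)$.

\subsection{The posterior given the sampling time}
Set
\[
\begin{array}{llll}
\alpha>0:&\rho(s)=s^{-1-\alpha},&\pi(db)=b^{\theta/\alpha-1}db,&\kappa=1,\\[2pt]
\alpha=0:&\rho(s)=s^{-1}e^{-s/n},&\pi=\delta_\theta,&\kappa=1+1/n,
\end{array}
\]
and $\psi=\int_0^\infty(1-e^{-s})\rho(s)ds$. Thus $\psi=\Gamma(1-\alpha)/\alpha$ or $\psi=\log(1+n)$. Under $\mathbb P_b$, let $\mu=\sum_ks_k\delta_{y_k}$, where the points $(s_k,y_k)$ form a Poisson process with intensity $b\rho(s)ds\,G(dy)$. Write $|\mu|$ for the total mass, and define
\[
\ell(\mu)=\sum_{i=1}^n\log(\phi*\mu)(X_i)-|\mu|,\qquad
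\Q(db,d\mu)=Z^{-1}e^{\ell(\mu)}\,\mathbb P_b(d\mu)\,\pi(db),
\]
where $Z$ normalizes $\Q$. Let $\mathcal M$ be the prior expectation of $\prod_if(X_i)$.

\begin{prop}\label{poisson}
Under $\Q$, $F=\mu/|\mu|$ has the posterior law, and $\kappa|\mu|\sim\mathrm{Gamma}(n+\theta)$. Moreover $Z=n^{O(1)}n^ne^{-n}\mathcal M$.
\end{prop}
\begin{proof}
We have $e^{\ell(\mu)}=|\mu|^ne^{-|\mu|}\prod_if(X_i)$. If $\alpha=0$, then $F$ is a Dirichlet process independent of $|\mu|/n\sim\mathrm{Gamma}(\theta)$, and the claims follow. If $\alpha>0$, put $b=\lambda^\alpha$. Then $\mathbb P_b$ is the law of $\lambda\mu$ under $\mathbb P_1$. For $\Phi\ge0$, the substitution $u=\lambda|\mu|$ gives
\[
\int\E_b\big[e^{\ell(\mu)}\Phi(F,|\mu|)\big]\pi(db)
=\alpha\,\E_1\Big[|\mu|^{-\theta}\prod_if(X_i)\int_0^\infty u^{n+\theta-1}e^{-u}\Phi(F,u)\,du\Big].
\]
Weighting $\mathbb P_1$ by $|\mu|^{-\theta}$ gives $F$ the Pitman--Yor law \cite{PY97}. Stirling's formula gives the size of $Z$.
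\end{proof}

\begin{rem}
Here $\lambda$ is the sampling time, and the proof is the randomization of \cite[Corollary 2.1]{James19} with the likelihood inserted.
\end{rem}

Put $p=\phi*\mu$. Given $\mu$, draw independent $Y_i$ with laws $\phi(X_i-y)\mu(dy)/p(X_i)$. Let $Y_1^*,\ldots,Y_K^*$ be their distinct values, with multiplicities $n_j$. We use the following form of the Palm formula for a Poisson process, see \cite{JLP}. Suppose that the intensity is $\rho(s)ds\,a(dy)$, with $a$ finite and diffuse. After weighting by $e^{\ell(\mu)}$, the unnormalized law of $Y=(Y_i)$ is
\begin{equation}\label{palm}
e^{-\psi|a|}\prod_{j=1}^K\Big\{a(dY_j^*)\int_0^\infty s^{n_j}e^{-s}\rho(s)ds\Big\}\prod_{i=1}^n\phi(X_i-Y_i).
\end{equation}
For $a=bG$, conditionally on $(b,Y)$,
\begin{equation}\label{post}
\mu=\mu'+\sum_{j=1}^KJ_j\delta_{Y_j^*}.
\end{equation}
The terms are independent, $\kappa J_j\sim\mathrm{Gamma}(n_j-\alpha)$, and $\mu'$ has intensity $bs^{-1-\alpha}e^{-\kappa s}ds\,G(dy)$. For $\alpha>0$, \eqref{palm} also shows that $\psi b\sim\mathrm{Gamma}(K+\theta/\alpha)$ given $Y$.

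From now on ``w.h.p.'' means with $\Q$-probability tending to one, uniformly in $\sigma$ and in the sample in $\mathcal E_n$. In particular $\big||\mu|-n\big|\le L\sqrt n$ w.h.p.

\section{The measure $\mu$ on a block, given $b$ and the remaining atoms}\label{s2}
\subsection{A lower bound for the local marginal likelihood}
Approximating a Gaussian mixture by matching moments is an idea of \cite{GV01}. We use a quadrature whose error has a fixed sign.

\begin{lem}\label{mimic}
Let $I$ be a block. Let the atoms of $\mu_1$ form a Poisson process on $(0,\infty)\times I$, with total intensity $T<\infty$ and intensity density at least $\exp(-L^C)$ on $(0,2n]\times I$. Then for every finite measure $\mu_0$,
\[
\E\,e^{\ell(\mu_0+\mu_1)}\ge\exp\Big\{\sup_\nu\ell(\mu_0+\nu)-T-L^{C'}|I|\Big\},
\]
where the supremum is over finite measures on $I$, and $C'$ is a constant.
\end{lem}
\begin{proof}
The derivative of $a\mapsto\ell(\mu_0+a\nu)$ is at most $n/a-|\nu|$, so we may assume $|\nu|\le n$. Put $d=\lceil L\rceil$. Consider one cell, translated to $[-1/2,1/2]$, and let $\tilde\nu=e^{-y^2/2}\nu$ on it.

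If $\tilde\nu$ has at most $d+1$ support points, put $\tilde\nu'=\tilde\nu$. Otherwise let $\tilde\nu'$ be its Gauss--Lobatto quadrature \cite{KS}. This is a positive measure on the two endpoints and $d-1$ interior nodes $y_j$, with the same moments as $\tilde\nu$ up to order $2d-1$. The function $y\mapsto e^{xy}$ has a nonnegative derivative of order $2d$. Hence its difference from its Hermite interpolant at these nodes is a nonnegative multiple of $(y^2-1/4)\prod_j(y-y_j)^2\le0$. It follows that $\int e^{xy}d\tilde\nu'\ge\int e^{xy}d\tilde\nu$ for every real $x$.

Thus $\nu'=e^{y^2/2}\tilde\nu'$ satisfies $\phi*\nu'\ge\phi*\nu$ everywhere. On the cell, $e^{y^2/2}$ exceeds its Taylor polynomial of degree $2d-2$ by an amount in $[0,2\cdot8^{-d}]$. So the mass grows by a factor at most $1+2\cdot 8^{-d}\le1+2n^{-2}$. Doing this in every cell gives $\ell(\mu_0+\nu')\ge\ell(\mu_0+\nu)-1$. Adding atoms of mass zero, we may suppose that $\nu'$ has exactly $d+1$ atoms for each cell.

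Consider the event that $\mu_1$ has exactly $d+1$ atoms in each cell, and that they can be matched to those of $\nu'$ with locations within $n^{-4}$ and masses larger by at most $n^{-4}$. Its probability is at least
\[
e^{-T}\big\{(n^{-8}e^{-L^C})^{d+1}/(d+1)!\big\}^{|I|}.
\]
All distances from the data to $I$ are at most $4An$. So on this event $\ell(\mu_0+\mu_1)\ge\ell(\mu_0+\nu')-2$.
\end{proof}

\subsection{Large and small atoms, and the range of $b$}
Let $Q=L^a$ for a fixed $a\ge0$. Exponents hidden in $\lesssim$ will not depend on $a$. For a cell $c\subset\Rg$ put $s_c=(1+m_c)/Q$. Over $c$, split $\rho(s)$ into $\rho(s\vee s_c)$ and the nonnegative remainder, which vanishes for $s>s_c$. Under $\mathbb P_b$ this gives $\mu=\mu_1+\mu_2$ with independent terms. All atoms outside $\Rg$ are assigned to $\mu_1$. We extend $\Q$ to the pair $(\mu_1,\mu_2)$ using the same weight $e^{\ell(\mu)}$. Note that
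\begin{equation}\label{levy}
\int_0^\infty\rho(s\vee s_c)ds\le CLs_c^{-\alpha},\qquad\int_0^{s_c}s\rho(s)ds\le Cs_c^{1-\alpha}.
\end{equation}
When $b\ge1/n$, the restriction $\mu_1|_I$ to a block satisfies the density condition of Lemma~\ref{mimic}.

Let $\ell^*$ be the supremum of $\ell$ over all finite measures, so that $e^{\ell^*}=n^ne^{-n}\sup_F\prod_if(X_i)$.

\begin{lem}\label{global}
For $\Lambda=L^C/\sigma$ with $C$ large enough, $Z\ge\exp(\ell^*-\Lambda)$. If $\alpha>0$, then w.h.p.
\[
1/n\le b\le\bar b:=5n^\alpha\Lambda^{1-\alpha}/\psi .
\]
\end{lem}
\begin{proof}
Projecting a measure onto the convex hull of the data does not decrease $\ell$. So $\ell^*$ is a supremum over measures on $\Rg$. Take $Q=1$, and $b\in[1,2]$ or $b=\theta$. Apply Lemma~\ref{mimic} with $I=\Rg$ and $\mu_0=\mu-\mu_1|_\Rg$. Here $T\le CL$ and $|\Rg|\lesssim1/\sigma$. Also $\ell(\mu_0+\nu)\ge\ell(\nu)-|\mu_0|$ and $\E_be^{-|\mu_0|}\ge e^{-\psi b}$. This proves the first claim.

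For $\alpha>0$ and $v>0$ we have $\mathbb P_b(|\mu|\le2n)\le\exp(2nv-\psi bv^\alpha)$. With $v=\Lambda/n$,
\[
\Q(b>\bar b,\ |\mu|\le2n)\le e^{3\Lambda}\int_{\bar b}^\infty b^{\theta/\alpha-1}e^{-\psi b(\Lambda/n)^\alpha}db\le n^Ce^{-2\Lambda}.
\]
The lower bound on $b$ follows from its gamma law given $Y$, whose shape is at least $1+\theta/\alpha>0$.
\end{proof}

Call $b$ \emph{admissible} if it lies in this range, or if $\alpha=0$. By (G) and \eqref{slow}, admissible values satisfy
\begin{equation}\label{bG}
bG(c)\lesssim(1+m_c)^\alpha\quad(c\subset\Rg),\qquad bG(\Rg^c)\le C .
\end{equation}

\begin{lem}\label{local}
The following hold w.h.p.
\begin{enumerate}
\item[(i)] For every block $I$ and every finite measure $\nu$ on $I$,
\[
\ell(\mu-\mu_1|_I+\nu)-\ell(\mu)\lesssim Q^\alpha|I| .
\]
\item[(ii)] For every cell $c\subset\Rg$, $\mu_2(c)\lesssim Q^{\alpha-1}(1+m_c)$.
\end{enumerate}
\end{lem}
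\begin{proof}
Fix an admissible $b$. By \eqref{levy} and \eqref{bG}, the intensity of $\mu_1$ over a cell is $\lesssim Q^\alpha$. Put $\mu_0=\mu-\mu_1|_I$ and $\ell_I^*=\sup_\nu\ell(\mu_0+\nu)$. Lemma~\ref{mimic} gives
\begin{equation}\label{evid}
\E_b[e^{\ell(\mu)}\mid\mu_0]\ge\exp(\ell_I^*-D|I|),\qquad D=L^CQ^\alpha .
\end{equation}
Hence $\Q(\ell(\mu)<\ell_I^*-D|I|-L^2\mid b,\mu_0)\le e^{-L^2}$. There are at most $n^3$ blocks, so (i) follows.

For (ii), let $\rho_2(ds,dy)$ be the intensity of $\mu_2$ over $c$. By \eqref{levy} and \eqref{bG},
\[
T_2:=\int(e^{s/s_c}-1)\rho_2(ds,dy)\lesssim Q^\alpha .
\]
Tilting by $e^{\mu_2(c)/s_c}$ adds to $\mu$ an independent measure $\mu''$ on $c$, with intensity $(e^{s/s_c}-1)\rho_2$. Using \eqref{evid} with $I=c$,
\[
\E_b[e^{\mu_2(c)/s_c}e^{\ell(\mu)}]=e^{T_2}\,\E_be^{\ell(\mu+\mu'')}\le e^{T_2}\,\E_be^{\ell_c^*}\le e^{T_2+D}\,\E_be^{\ell(\mu)}.
\]
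So $\mu_2(c)\le s_c(T_2+D+L^2)$ outside an event of conditional $\Q$-probability at most $e^{-L^2}$. A union bound over the cells finishes the proof.
\end{proof}

\subsection{First bounds on $p=\phi*\mu$}
\begin{lem}\label{crude}
There are a constant $C_0$ and a number $w_0=L^C$ such that the following hold w.h.p.
\begin{enumerate}
\item[(i)] $p(X_i)\ge\exp(-L^C)$ and $\Q(|Y_i-X_i|>w_0\mid\mu)=\negl$ for all $i$.
\item[(ii)] $p(x)\ge m(x)/L^3$ whenever $m(x)\ge L^{C_0}$.
\item[(iii)] $p(x)\lesssim1+m(x)$ for all $x$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma~\ref{local}(i) with $Q=1$, adding an atom to $\mu$ at a point of $\Rg$ increases $\ell$ by $\lesssim1$.

A unit atom at $X_i$ increases $\ell$ by at least $\log(\phi(0)/p(X_i))-1$. This gives the bound on $p(X_i)$. The conditional probability in (i) is at most $2n\phi(w_0)/p(X_i)$, which is negligible for suitable $w_0$.

For (ii) write $m=m(x)$ and suppose that $p(x)<m/L^3$. If $0\le y\le1/L$ and $|z|\le L$, then $\phi(z+y)\le e\phi(z)$. Hence $p\le3m/L^3$ on $[x,x+1/L]$. By \eqref{counts}, this interval holds at least $m/(2L)$ observations when $C_0\ge4$. An atom of mass $m/L^2$ at $x$ therefore increases $\ell$ by at least $m/(2L)-m/L^2$. For large $C_0$ this is impossible.

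For (iii), let $N_Y$ be the counting measure of $Y$. By \eqref{post}, for any set $B$,
\[
\E_\Q[e^{\mu(B)/2}\mid b,Y]\le2^{N_Y(B)}e^{CbG(B)} .
\]
By (i), \eqref{counts} and \eqref{slow}, w.h.p. $N_Y(c)\lesssim1+m_c$ for all cells and $N_Y(\Rg^c)=0$. With \eqref{bG} and Markov's inequality, w.h.p. $\mu(c)\lesssim1+m_c$ for all $c\subset\Rg$, and $\mu(\Rg^c)\lesssim1$. Mass at distance more than $L$ from $x$ contributes negligibly to $p(x)$.
\end{proof}

\section{Supremum norm bounds for $f$ given $(X,\sigma)$}\label{s3}
\subsection{Two facts about Gaussian convolutions}
The first construction is that of \cite{KRV}.

\begin{lem}\label{bias}
There is a function $h$ with $\int h=n$ and $\int|h|\le Cn$ such that, for $|x|\le3A/\sigma$,
\[
|\phi*h-m|\lesssim\sigma^\beta m+\negl,\qquad|h-m|\le m/2+\negl .
\]
On $\{|x|>2A/\sigma\}$, both the supremum and the integral of $|h|+|\phi*h|$ are at most $C/n$.
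\end{lem}
\begin{proof}
Let $\mathcal Du=u-\phi*u$ and $h=\sum_{j=0}^r\mathcal D^jm$. Then $\phi*h=m-\mathcal D^{r+1}m$. The operator $\mathcal D^j$ is a finite signed combination of Gaussian convolutions and the identity. It annihilates polynomials of degree less than $2j$.

For $|x|\le3A/\sigma$, condition (F) shows that the Taylor polynomial of $m$ at $x$, of degree $r$, has coefficients $\lesssim m(x)$. Within distance $L$ of $x$, its remainder is $\lesssim\sigma^\beta m(x)$, and $|m-m(x)|\lesssim\sigma^{\beta\wedge1}m(x)$. Greater distances contribute negligibly. This bounds $\mathcal D^{r+1}m$, and $\mathcal D^jm$ for $j\ge1$, as required. The last assertion follows from the choice of $A$.
\end{proof}

Now let $k(x)=(\pi x)^{-1}\sin(2Lx)e^{-x^2/2}$, and let $\xi$ be a standard normal variable.

\begin{lem}\label{analytic}
Let $\Delta$ be a signed measure of total variation at most $n^2$. Put $\delta=\phi*\Delta$ and $S(x)=\sup_{|y-x|\le L}|\delta(y)|$.
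\begin{enumerate}
\item[(i)] $\phi*k*\Delta=\delta+\negl$ and $|\delta'(x)|\le CL^2S(x)+\negl$.
\item[(ii)] Let $w\ge L^4$ and $\chi(y)=\exp\{-(y-t)^2/(2w^2)\}$. For $|x-t|\le3wL$,
\[
\phi*(\chi\Delta)(x)=\chi(x)\{\delta(x)+\tilde\delta(x)\},\qquad|\tilde\delta(x)|\lesssim S(x)/w+\negl .
\]
\end{enumerate}
\end{lem}
\begin{proof}
The Fourier transform of $k$ at $u$ is $\mathbb P(|u+\xi|\le2L)$, which is $1-\negl$ for $|u|\le L$. By Fourier inversion, $\phi*k-\phi$ is negligible on the strip $|\mathrm{Im}\,z|\le1$. So on that strip $\delta(z)=\int k(z-y)\delta(y)dy+\negl$.

For real $u$ and complex $|\zeta|\le2/L$ we have $|k(u+\zeta)|\le CLe^{-u^2/4}$. Hence $|\delta(x+\zeta)|\le CLS(x)+\negl$. Cauchy's estimate then gives
\begin{equation}\label{cauchy}
|\delta'(x+\zeta)|\le CL^2S(x)+\negl\qquad(|\zeta|\le1/L),
\end{equation}
which proves (i).

For (ii) put $\zeta=(t-x)/w^2+i\xi/w$. Then $\chi(y)=\chi(x)\E e^{\zeta(y-x)}$, and $\phi(x-y)e^{\zeta(y-x)}=e^{\zeta^2/2}\phi(x+\zeta-y)$. Therefore
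\[
\phi*(\chi\Delta)(x)=\chi(x)\,\E[e^{\zeta^2/2}\delta(x+\zeta)].
\]
The variable inside the expectation is bounded by $n^2$, so the event $|\xi|>L$ contributes negligibly. Off this event $|\zeta|\le4L/w\le1/L$, and \eqref{cauchy} applies.
\end{proof}

\subsection{The pointwise bound}
The proof compares $\mu$ with a measure moved slightly towards $h$ near the point of largest error. This use of a cutoff is borrowed from interior energy estimates for elliptic equations and their Galerkin approximations \cite{NS}.

\begin{thm}\label{sup}
Assume (F) and (G), and fix $\eta\in(0,1)$. There is a constant $C$ such that, uniformly over samples in $\mathcal E_n$ and over $n^{-1}\le\sigma\le n^{-\eta}$, the $\Pi(\cdot\mid X,\sigma)$-probability of the event
\[
|f(x)-f_0(x)|\le(\log n)^C\Big\{\sigma^\beta f_0(x)+\sqrt{\frac{f_0(x)}{n\sigma}}+\frac1{n\sigma}\Big\}\quad\text{for all }x\in\mathbb R
\]
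tends to one.
\end{thm}
\begin{proof}
Put $\omega=\sqrt{1+m}+\sigma^\beta(1+m)$. In the new scale the claim is
\begin{equation}\label{claim}
|nf-m|\lesssim\omega .
\end{equation}
Let $Q$ and $w$ be powers of $L$, to be chosen. Until they are chosen, no hidden exponent depends on them. We work on the event where $\big||\mu|-n\big|\le L\sqrt n$ and Lemmas~\ref{local} and \ref{crude} apply. Define
\[
\Delta=(h-k*\mu_2)\,dx-\mu_1,\qquad\delta=\phi*\Delta=\phi*h-p+\negl .
\]
Since $nf=np/|\mu|$ and $p\lesssim1+m$, we have $|nf-p|\lesssim\omega$. By Lemma~\ref{bias} it is therefore enough to prove $|\delta|\lesssim\omega$.

Choose $t$ with $|\delta(t)|/\omega(t)\ge\frac12\sup|\delta|/\omega$. Put $M=|\delta(t)|$ and $m_0=m(t)$. We must show that $M\lesssim\omega(t)$. Lemmas~\ref{crude}(iii) and \ref{bias} give $M\lesssim1+m_0$. So we may assume $m_0>2L^{C_0}$ and $M>1$.

Then $|t|\le A/\sigma$, and $W=[t-3wL,t+3wL]$ lies in $\Rg$. By \eqref{slow} and Lemma~\ref{crude}, within distance $L$ of $W$ we have
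\begin{equation}\label{window}
|\delta|\le4M,\qquad m_0/2\le m\le2m_0,\qquad m_0\lesssim p\lesssim m_0 .
\end{equation}

\emph{The competitor.} Let $I$ be the block of cells that meet $[t-wL,t+wL]$. On $I$ we have $h\ge m_0/5$, while Lemma~\ref{local}(ii) gives $|k*\mu_2|\lesssim Q^{\alpha-1}m_0$. Fix $Q$ so large that $h-k*\mu_2\ge0$ on $I$. Take $\chi$ as in Lemma~\ref{analytic} and $\epsilon=w^{-2}$. Then $\mu_1|_I+\epsilon\chi\Delta|_I$ is a positive measure on $I$. Set
\[
q=\phi*(\chi\Delta|_I),\qquad u=q/p .
\]
Lemma~\ref{local}(i) gives
\begin{equation}\label{gain}
\sum_{i=1}^n\log\{1+\epsilon u(X_i)\}-\epsilon\int q\ \lesssim\ Qw .
\end{equation}

Off $W$ we have $|q(x)|\le n^2\phi(\mathrm{dist}(x,I))$, and this distance is at least $wL$. By Lemma~\ref{crude}(i), for large $w$ the part of \eqref{gain} coming from outside $W$ is negligible.

Since $\chi$ is negligible off $I$, Lemma~\ref{analytic}(ii) gives, on $W$,
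\[
q=\chi(\delta+\tilde\delta)+\negl,\qquad|\tilde\delta|\lesssim M/w .
\]
Applying Lemma~\ref{analytic}(i) to $q$ and to $p$, and using \eqref{window}, we get $|u|+|u'|\lesssim M/m_0\lesssim1$ on $W$. So $\epsilon|u|\le1/2$ there for large $w$. Now $\log(1+z)\ge z-z^2$ for $|z|\le1/2$. Dividing \eqref{gain} by $\epsilon$, and writing $m-p=\delta+(m-\phi*h)+\negl$, we obtain
\begin{equation}\label{four}
\int_Wu\delta+\int_Wu(m-\phi*h)+\int_Wu\,(dN_X-m\,dx)-\epsilon\int_Wu^2dN_X\ \lesssim\ Qw^3 .
\end{equation}

\emph{The four terms.} The first is at least
\[
\frac12\int_W\frac{\chi\delta^2}p-\frac12\int_W\frac{\chi\tilde\delta^2}p-\negl .
\]
Since $|\delta'|\le CL^2M$ near $t$, we have $|\delta|\ge M/2$ on an interval of length $1/(CL^2)$ around $t$. Hence $\int_W\chi\delta^2/p\ge M^2/(L^Cm_0)$. On the other hand $\int_W\chi\tilde\delta^2/p\lesssim M^2/(wm_0)$.

By Lemma~\ref{bias}, the second term has absolute value $\lesssim wM\sigma^\beta$. By \eqref{counts} and integration by parts, the third has absolute value $\lesssim w(M/m_0)\sqrt{wm_0}$. Both bounds are $\lesssim w^2M\omega(t)/m_0$. Since $N_X(W)\lesssim wm_0$, the fourth has absolute value $\lesssim M^2/(wm_0)$.

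Multiplying \eqref{four} by $m_0\le\omega(t)^2$ therefore gives
\[
L^{-C}M^2\le L^C\big\{M^2/w+w^2M\omega(t)+Qw^3\omega(t)^2\big\},
\]
with $C$ independent of $w$. Fix $w\ge L^{2C+1}$, large enough also for the earlier steps. The first term on the right is absorbed by the left side, and $M\lesssim\omega(t)$ follows.
\end{proof}

\begin{cor}
With $\sigma=n^{-1/(2\beta+1)}$, the posterior contracts in supremum norm at the rate $(\log n)^Cn^{-\beta/(2\beta+1)}$, for every $\beta>0$ and $0\le\alpha<1$. Up to the logarithmic factor this is the minimax rate for H\"older smoothness $\beta$.
\end{cor}

\section{The law of $\sqrt n(H-H_n)$ given $(X,\sigma)$}\label{s4}
For a measure such as $F$, $G$, $N_X$ or $N_Y$, we write $F(t)$ for the mass of $(-\infty,t]$, and so on.

\subsection{Passing from $(H,X)$ to $(F,Y)$}
\begin{lem}\label{pass}
W.h.p.,
\[
\sup_t\big|\{nH(t)-N_X(t)\}-\{nF(t)-N_Y(t)\}\big|\lesssim\sqrt{n\sigma}+n\sigma^{1+\beta}.
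\]
\end{lem}
\begin{proof}
Let $v_t(x)=\int_{(-\infty,t]}\phi(x-y)F(dy)/f(x)$. This is nonincreasing in $x$, because the Gaussian family has monotone likelihood ratios. So $u_t=\mathbf 1_{(-\infty,t]}-v_t$ is bounded by $1$ and has total variation at most $2$. Put $\bar N(t)=\sum_iv_t(X_i)=\E_\Q[N_Y(t)\mid\mu]$. Since $F(t)=\int v_tf$, the quantity to be bounded equals
\[
\int u_t\,(nf\,dx-dN_X)+\{N_Y(t)-\bar N(t)\}.
\]
Let $J=[t-w_0,t+w_0]$. The integral of $|u_t|f$ off $J$ is at most $\mathbb P(|\xi|>w_0)$. By Lemma~\ref{crude}(i), $u_t(X_i)$ is negligible for $X_i\notin J$. The integral over $J$ is at most three times the supremum of $|n\int_{J'}f-N_X(J')|$ over intervals $J'\subset J$. By \eqref{claim} and \eqref{counts}, this is $\lesssim\sqrt{n\sigma}+n\sigma^{1+\beta}$.

Given $\mu$, $N_Y(t)$ is a sum of independent indicators, with variance at most $N_X(J)+\negl\lesssim n\sigma$. The same holds for $N_Y(t-)$. Apply Bernstein's inequality to both, at the points where $\bar N$ first reaches $1,\ldots,n-1$. Monotonicity between these points gives $\sup_t|N_Y(t)-\bar N(t)|\lesssim\sqrt{n\sigma}$ w.h.p.
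\end{proof}

When $\alpha>0$, the discount in \eqref{post} produces a bias, which the next lemma controls. Let $K(t)$ be the number of $j$ with $Y_j^*\le t$.

\begin{lem}\label{species}
Let $\alpha>0$ and $n^{1-\alpha}\sigma^{2-\alpha}\ge n^\eta$. Then w.h.p.
\[
b+K\lesssim n^{1-\eta},\qquad\sup_t|K(t)-\psi bG(t)|\lesssim n^{(1-\eta)/2}.
\]
\end{lem}
\begin{proof}
The hypothesis gives $\Lambda\le n$ and $\bar b\Lambda\lesssim n^\alpha\sigma^{\alpha-2}\le n^{1-\eta}$. Multiply the measure $a=bG$ by $e^v$ on $(-\infty,t]$. This multiplies \eqref{palm} by
\[
R_v=\exp\{vK(t)-(e^v-1)\psi bG(t)\}.
\]
The total mass of the modified \eqref{palm} is an expectation of $e^{\ell(\mu)}$, so it is at most $e^{\ell^*}$. By Lemma~\ref{global},
\[
\E_\Q[R_v;\ b\text{ admissible}]\le e^\Lambda\pi([1/n,\bar b])\le e^{2\Lambda}.
\]
Take $v=\pm\{\Lambda/(\psi\bar b)\}^{1/2}$, so that $|v|\le1$ and $|e^v-1-v|\le v^2$. For admissible $b$, Markov's inequality gives $|K(t)-\psi bG(t)|\le4(\psi\bar b\Lambda)^{1/2}$, outside an event of probability $2e^{-\Lambda}$. Apply this at the $j/n$ quantiles of $G$, including $t=\infty$, and use monotonicity between them.
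\end{proof}

\subsection{The Bernstein--von Mises theorem}
Let $\mathbb B$ be a standard Brownian bridge.

\begin{thm}\label{bvm}
Assume (F) and (G), and fix $\eta>0$. Consider the bandwidths $\sigma\ge1/n$ that satisfy
\begin{equation}\label{range}
\sqrt n\,\sigma^{1+\beta}\le n^{-\eta}\quad\text{and, if }\alpha>0,\quad n^{1-\alpha}\sigma^{2-\alpha}\ge n^\eta .
\end{equation}
Uniformly over these $\sigma$ and over samples in $\mathcal E_n$, the law of $\sqrt n(H-H_n)$ under $\Pi(\cdot\mid X,\sigma)$ converges to the law of $\mathbb B\circ H_0$. The convergence is in the bounded Lipschitz distance for the supremum norm.
\end{thm}
\begin{proof}
Decreasing $\eta$, we may assume $\sigma\le n^{-\eta}$. The bound in Lemma~\ref{pass} is then $o(\sqrt n)$. So it suffices to treat $\{nF-N_Y\}/\sqrt n$, and we do this conditionally on $(b,Y)$.

Relabel the $Y_i$ in increasing order. By the beta--gamma algebra, \eqref{post} can be realized as
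\[
\kappa\mu=\sum_{i=1}^nE_i\delta_{Y_i}+\Big\{\kappa\mu'-\sum_{j=1}^KJ_j'\delta_{Y_j^*}\Big\}.
\]
Here the $E_i$ are iid standard exponential. The $J_j'$ are iid $\mathrm{Gamma}(\alpha)$, or zero if $\alpha=0$.

We claim that the distribution function of the signed measure in braces is uniformly $o_P(\sqrt n)$. For $\alpha=0$ the measure is positive, with total mass $\mathrm{Gamma}(\theta)$. For $\alpha>0$ its distribution function has mean $\alpha\{\psi bG(t)-K(t)\}$. After centering, it is a difference of two processes with independent increments, whose variances are at most $C(b+K)$. The claim follows from Lemma~\ref{species} and Kolmogorov's maximal inequality.

With $S_j=\sum_{i\le j}(E_i-1)$ we conclude that, uniformly in $t$,
\[
\frac{nF(t)-N_Y(t)}{\sqrt n}=\frac1{\sqrt n}\Big\{S_{N_Y(t)}-\frac{N_Y(t)}nS_n\Big\}+o_P(1).
\]
By Lemma~\ref{crude}(i) and \eqref{counts}, $N_Y(t)/n-H_0(\sigma t)\to0$ uniformly in $t$, in probability. Donsker's theorem for $(S_j)$ completes the proof.
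\end{proof}

\begin{cor}\label{band}
Let $\sigma$ be as in Theorem~\ref{bvm} and let $0<\gamma<1$. Let $\hat H(t)$ be the posterior median of $H(t)$, and let $r_n$ be the posterior $\gamma$-quantile of $\|H-\hat H\|_\infty$. Then the credible band $\hat H\pm r_n$ contains $H_0$ with probability tending to $\gamma$.
\end{cor}
\begin{proof}
Each $\mathbb B(u)$ is centered Gaussian with variance at most $1/4$. So Theorem~\ref{bvm} gives $\sqrt n\|\hat H-H_n\|_\infty\to0$ on $\mathcal E_n$. It follows that $\sqrt n\,r_n$ tends to the $\gamma$-quantile of $\|\mathbb B\|_\infty$. Kolmogorov's theorem for $\sqrt n\|H_n-H_0\|_\infty$ gives the result.
\end{proof}

\begin{rem}\label{example}
The first condition in \eqref{range} is, up to $n^{-\eta}$, the familiar one for kernel estimators of a distribution function \cite{GN09}. Its exponent cannot be improved. In the original scale, for noninteger $\beta$, take
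\[
f_0(x)\propto\phi(x)\Big\{1+\sum_{j\ge1}2^{-j\beta}(1+\cos2^jx)\Big\},
\]
which satisfies (F). Choose $j$ with $2^j\in[2L/\sigma,4L/\sigma)$. The function $\phi(x)\cos2^jx$ has total variation at most $C2^j$. Its integral against $f_0$ is at least $2^{-j\beta}/C$, and by Parseval's formula its integral against any $\phi_\sigma*F$ is negligible. Hence $\|H-H_0\|_\infty\ge(\sigma/L)^{1+\beta}/C$ for every $F$.
\end{rem}

\subsection{Results for a fixed prior on $\sigma$}\label{fixed}
Now give $\sigma$ a prior $\varpi$, independent of $F$, such that for small $s$
\begin{equation}\label{hyper}
\varpi([s/2,s])\ge e^{-C/s},\qquad\varpi((0,s])\le e^{-1/(Cs)} .
\end{equation}
An example is a gamma law for $1/\sigma$. To prevent the posterior from oversmoothing we assume, as is usual for adaptive confidence sets \cite{Ray}, that $f_0$ is self-similar. We use the form
\begin{equation}\label{selfsim}
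\int_{|u|>R}|\hat f_0(u)|^2du\ge R^{-2\beta}/C\quad\text{for all large }R,
\end{equation}
where $\hat f_0$ is the Fourier transform. The density in Remark~\ref{example} has this property.

\begin{thm}\label{adapt}
Assume (F), (G), \eqref{hyper} and \eqref{selfsim}. Then, in probability,
\[
\Pi\big(\|f-f_0\|_\infty\le(\log n)^Cn^{-\beta/(2\beta+1)}\mid X\big)\to1 .
\]
If $\alpha=0$ or $2\beta(1-\alpha)>1$, the posterior law of $\sqrt n(H-H_n)$ converges in probability to that of $\mathbb B\circ H_0$, and the conclusion of Corollary~\ref{band} holds.
\end{thm}
\begin{proof}
Put $\sigma_n=n^{-1/(2\beta+1)}$. By Theorems~\ref{sup} and \ref{bvm}, it is enough to show that the posterior concentrates on $\sigma_n\lesssim\sigma\lesssim\sigma_n$.

\emph{The marginal likelihood.} Take $\sigma=\sigma_n$ and use the scale of Lemma~\ref{bias}. Let $B=\{x:f_0(\sigma x)>n^{-2}\}$. Then $\int_{B^c}m\to0$, so all observations lie in $B$ with probability tending to one. Lemma~\ref{bias} shows that $\int h^+\le n+1$. It also shows that $v=(\phi*h/m-1)\mathbf 1_B$ satisfies $|v|\lesssim\sigma^\beta$ and
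\[
\Big|\int vm\Big|=\Big|\int_{B^c}(\phi*h-m)\Big|\le1 .
\]
For $F$ proportional to $h^+$, the log likelihood ratio against the true density is thus at least $\sum_i\{v(X_i)-v(X_i)^2\}-1$. Since $n\sigma_n^{2\beta}=1/\sigma_n$, Chebyshev's inequality shows that this exceeds $-L^C/\sigma_n$ with probability tending to one.

Return to the original scale. A mixture with bandwidth $\sigma_n$ is also a mixture with any smaller bandwidth. Proposition~\ref{poisson} and Lemma~\ref{global} give $\mathcal M\ge e^{-2\Lambda}\sup_F\prod_if(X_i)$ for each $\sigma\in[\sigma_n/2,\sigma_n]$. With \eqref{hyper} we obtain, with probability tending to one,
\[
\int\prod_i\frac{f(X_i)}{f_0(X_i)}\,d\Pi\ge e^{-D_n},\qquad D_n=L^C/\sigma_n .
\]
By Fubini's theorem, a set $\mathcal S$ of parameters then has posterior probability tending to zero provided that there are events $\mathcal T_n$, of true probability tending to one, with
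\begin{equation}\label{test}
e^{D_n}\int_{\mathcal S}P_f^n(\mathcal T_n)\,d\Pi\to0 .
\end{equation}

\emph{The range of $\sigma$.} For $\mathcal S=\{\sigma\le1/(LD_n)\}$, \eqref{test} follows from \eqref{hyper}, with $\mathcal T_n$ the whole sample space.

Next define $R$ by $nR^{-2\beta}=LD_n$, so that $1/R\lesssim\sigma_n$. Let $\mathcal S=\{\sigma\ge L/R\}$. Take an even Schwartz function $k_0$ with $\mathbf 1_{[-1,1]}\le\hat k_0\le\mathbf 1_{[-2,2]}$, and put $\Psi=f_0-f_0*\{Rk_0(R\,\cdot)\}$.

By (F), $f_0$ is uniformly H\"older of order $\beta$, so $\|\Psi\|_\infty\le CR^{-\beta}$. Parseval's formula and \eqref{selfsim} give $\int\Psi f_0\ge R^{-2\beta}/C$. On $\mathcal S$,
\[
\Big|\int\Psi f\Big|\le\int_{|u|>R}e^{-\sigma^2u^2/2}du=\negl .
\]
Let $\mathcal T_n=\{n^{-1}\sum_i\Psi(X_i)\ge\frac12\int\Psi f_0\}$. By Hoeffding's inequality, both $P_{f_0}^n(\mathcal T_n^c)$ and $\sup_{\mathcal S}P_f^n(\mathcal T_n)$ are at most $\exp(-nR^{-2\beta}/C)=\exp(-LD_n/C)$. This gives \eqref{test}.
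\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Cas14} Castillo, I. (2014). On Bayesian supremum norm contraction rates. \emph{Ann. Statist.} 42.
\bibitem{Cas17} Castillo, I. (2017). P\'olya tree posterior distributions on densities. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 53.
\bibitem{CN} Castillo, I. and Nickl, R. (2014). On the Bernstein--von Mises phenomenon for nonparametric Bayes procedures. \emph{Ann. Statist.} 42.
\bibitem{CR} Castillo, I. and Rousseau, J. (2015). A Bernstein--von Mises theorem for smooth functionals in semiparametric models. \emph{Ann. Statist.} 43.
\bibitem{FNV} Franssen, S., Nguyen, J. and van der Vaart, A. (2024). The Bernstein--von Mises theorem for semiparametric mixtures. arXiv preprint.
\bibitem{FV} Franssen, S. and van der Vaart, A. (2022). Bernstein--von Mises theorem for the Pitman--Yor process of nonnegative type. \emph{Electron. J. Stat.} 16.
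\bibitem{GV01} Ghosal, S. and van der Vaart, A. (2001). Entropies and rates of convergence for maximum likelihood and Bayes estimation for mixtures of normal densities. \emph{Ann. Statist.} 29.
\bibitem{GV07} Ghosal, S. and van der Vaart, A. (2007). Posterior convergence rates of Dirichlet mixtures at smooth densities. \emph{Ann. Statist.} 35.
\bibitem{GN09} Gin\'e, E. and Nickl, R. (2009). An exponential inequality for the distribution function of the kernel density estimator, with applications to adaptive estimation. \emph{Probab. Theory Related Fields} 143.
\bibitem{GN11} Gin\'e, E. and Nickl, R. (2011). Rates of contraction for posterior distributions in $L^r$-metrics, $1\le r\le\infty$. \emph{Ann. Statist.} 39.
\bibitem{HRS} Hoffmann, M., Rousseau, J. and Schmidt-Hieber, J. (2015). On adaptive posterior concentration rates. \emph{Ann. Statist.} 43.
\bibitem{James08} James, L. F. (2008). Large sample asymptotics for the two-parameter Poisson--Dirichlet process. \emph{IMS Collections} 3.
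\bibitem{James19} James, L. F. (2019). Stick-breaking Pitman-Yor processes given the species sampling size. arXiv preprint.
\bibitem{JLP} James, L. F., Lijoi, A. and Pr\"unster, I. (2009). Posterior analysis for normalized random measures with independent increments. \emph{Scand. J. Stat.} 36.
\bibitem{KS} Karlin, S. and Studden, W. J. (1966). \emph{Tchebycheff Systems}. Interscience.
\bibitem{KRV} Kruijer, W., Rousseau, J. and van der Vaart, A. (2010). Adaptive Bayesian density estimation with location-scale mixtures. \emph{Electron. J. Stat.} 4.
\bibitem{Lo83} Lo, A. Y. (1983). Weak convergence for Dirichlet processes. \emph{Sankhy\=a A} 45.
\bibitem{Lo84} Lo, A. Y. (1984). On a class of Bayesian nonparametric estimates: I. Density estimates. \emph{Ann. Statist.} 12.
\bibitem{Nau} Naulet, Z. (2022). Adaptive Bayesian density estimation in sup-norm. \emph{Bernoulli} 28.
\bibitem{NS} Nitsche, J. A. and Schatz, A. H. (1974). Interior estimates for Ritz--Galerkin methods. \emph{Math. Comp.} 28.
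\bibitem{PY97} Pitman, J. and Yor, M. (1997). The two-parameter Poisson--Dirichlet distribution derived from a stable subordinator. \emph{Ann. Probab.} 25.
\bibitem{Ray} Ray, K. (2017). Adaptive Bernstein--von Mises theorems in Gaussian white noise. \emph{Ann. Statist.} 45.
\bibitem{RR} Rivoirard, V. and Rousseau, J. (2012). Bernstein--von Mises theorem for linear functionals of the density. \emph{Ann. Statist.} 40.
\bibitem{Scr} Scricciolo, C. (2014). Adaptive Bayesian density estimation in $L^p$-metrics with Pitman--Yor or normalized inverse-Gaussian process kernel mixtures. \emph{Bayesian Anal.} 9.
\bibitem{STG} Shen, W., Tokdar, S. T. and Ghosal, S. (2013). Adaptive Bayesian multivariate density estimation with Dirichlet mixtures. \emph{Biometrika} 100.
\end{thebibliography}
\end{document}
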